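\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\BV}{BV}
\numberwithin{equation}{section}

\title[Concentration of entropy dissipation]{On the concentration of entropy dissipation for scalar conservation laws in one and several space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

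\begin{abstract}
We prove that the entropy dissipation of a bounded entropy solution to a scalar conservation law in one space dimension is carried by countably many Lipschitz curves, assuming only that the flux is locally Lipschitz. In every dimension $d\ge2$ we disprove the corresponding conjecture: for a suitable smooth genuinely nonlinear flux, part of the dissipation takes place at continuity points of the solution and gives no mass to sets of Hausdorff dimension less than $d+1$.

We also show that the dissipation is always singular with respect to the Lebesgue measure, so that this example is optimal. A second example has a flux of any prescribed finite regularity which satisfies the nonlinearity condition of Lions, Perthame and Tadmor.
\end{abstract}

\maketitle

\section{Introduction}

Let $u$ be the entropy solution of the Cauchy problem
\begin{equation}\label{E_cl}
u_t+\dv_x f(u)=0\quad\text{in }\R^+\times\R^d,\qquad u(0)=u_0\in L^\infty(\R^d),
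\end{equation}
where $f:\R\to\R^d$ is locally Lipschitz. If $\eta$ is convex and $q'=\eta'f'$, the \emph{entropy dissipation}
\[
\mu_\eta:=-\big(\eta(u)_t+\dv_x q(u)\big)
\]
is a nonnegative Radon measure on $\R^+\times\R^d$. We write $\mu$ for the dissipation of $u^2/2$. When $u\in\BV$, the chain rule shows that only shocks contribute to $\mu_\eta$. The \emph{concentration problem} asks whether, also for $L^\infty$ data, $\mu_\eta$ is carried by a countably $d$-rectifiable set.

For $d=1$ the answer is positive. De Lellis and Rivi\`ere \cite{DLR} treated fluxes whose second derivative has isolated zeros. Bianchini and Marconi \cite{BM} obtained the result for every smooth flux, from a fine description of the characteristics. For weak solutions whose entropy productions are signed measures, it was then proved by Marconi \cite{Mar} for Burgers' equation, and by Ancona, Marconi and Talamini \cite{AMT} for nondegenerate $C^2$ fluxes.

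For $d\ge2$ some nonlinearity is needed in every direction, since otherwise the solution may depend in an arbitrary way on one of the variables. The usual assumption is \emph{genuine nonlinearity}: for every unit vector $(\xi_0,\xi)\in\R\times\R^d$
\begin{equation}\label{E_gnl}
\mathcal L^1\big(\{v:\xi_0+\xi\cdot f'(v)=0\}\big)=0,
\end{equation}
where $v$ varies in an interval containing the range of $u$. Its quantitative form, due to Lions, Perthame and Tadmor \cite{LPT}, requires that for some $C,\alpha>0$
\begin{equation}\label{E_lpt}
\mathcal L^1\big(\{v:|\xi_0+\xi\cdot f'(v)|\le\delta\}\big)\le C\delta^\alpha
\end{equation}
for all $\delta>0$ and all unit vectors. For sufficiently smooth fluxes satisfying \eqref{E_gnl}, De Lellis, Otto and Westdickenberg \cite{DOW} proved that the jump set
\[
J:=\Big\{X\in\R^+\times\R^d:\limsup_{r\to0}r^{-d}\mu(B_r(X))>0\Big\}
\]
is countably $d$-rectifiable. It has been conjectured that $\mu$ is concentrated on $J$: see \cite{DOW,COW,Sil}, and \cite{AMT}, where the question is recorded as open. Continuous entropy solutions do not dissipate \cite{BBM,Sil}. Moreover, for $f\in C^2$ satisfying \eqref{E_lpt}, Silvestre \cite{Sil} proved that $u$ is continuous outside $J$ and that $\mu$ is concentrated on the closure of $J$.

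We show that concentration is a one-dimensional phenomenon, and we determine what remains of it in higher dimension. The first result removes the smoothness assumption from the theorem of \cite{BM}.

\begin{mainthm}\label{T_1d}
Let $d=1$ and let $f$ be locally Lipschitz. There are countably many Lipschitz curves $t\mapsto\gamma(t)$ such that, for every convex $\eta$, the measure $\mu_\eta$ is concentrated on the union of their graphs.
\end{mainthm}

The proof uses a version, for a single value $k$, of the admissible boundaries of \cite{BM}. We cut the half-plane along curves which can absorb $(u-k)^+$ and $(u-k)^-$ but cannot emit them. Between two such curves these two quantities are dissipated in equal amounts, and if the curves start close to each other, one of them is typically almost absent.

In arbitrary dimension the following holds, with no nonlinearity assumption.

\begin{mainthm}\label{T_sing}
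Let $d\ge1$ and let $f$ be locally Lipschitz. For every convex $\eta$ the measure $\mu_\eta$ is singular with respect to $\mathcal L^{d+1}$.
\end{mainthm}

Our main result is that the conjecture is false for every $d\ge2$, and that Theorem~\ref{T_sing} is sharp. We say that $u$ is continuous at $X$ if its essential oscillation on $B_r(X)$ tends to $0$ with $r$.

\begin{mainthm}\label{T_smooth}
Let $d\ge2$ and let $\omega:(0,1)\to\R^+$ satisfy $\omega(r)\to+\infty$ as $r\to0$. There exist a flux $f\in C^\infty([0,1];\R^d)$ satisfying \eqref{E_gnl}, an entropy solution $u$ of \eqref{E_cl} with values in $[0,1]$ and a compact set $K\subset\R^+\times\R^d$ such that
\begin{enumerate}[(1)]
\item $\mu(K)>0$;
\item $u$ is continuous at every point of $K$, $K\cap J=\emptyset$, and $\mu\llcorner K$ vanishes on every set of $\sigma$-finite $\mathcal H^d$ measure;
\item there are $C,r_0>0$ such that $\mu(K\cap B_r(X))\le C\omega(r)r^{d+1}$ for $X\in K$, $r<r_0$.
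\end{enumerate}
\end{mainthm}

Taking $\omega(r)=\log(1/r)$, we see that no set of Hausdorff dimension less than $d+1$ carries $\mu$. By Theorem \ref{T_sing}, properties (1) and (3) are incompatible when $\omega$ is bounded.

The stronger assumption \eqref{E_lpt} does not restore concentration. In particular the closure cannot be removed from the theorem of \cite{Sil}.

\begin{mainthm}\label{T_lpt}
Let $d\ge2$ and $m\ge2$ be integers. There exist a flux $f\in C^m([0,1];\R^d)$ satisfying \eqref{E_lpt} for some $C,\alpha>0$, an entropy solution $u$ with values in $[0,1]$ and a compact set $K$ for which properties (1) and (2) of Theorem \ref{T_smooth} hold.
\end{mainthm}

Both examples rest on the following mechanism. A planar shock is folded into a fine sawtooth. This increases its area but not its dissipation. The slope of the teeth is chosen so that Oleinik's condition holds with equality at several intermediate states, and then each tooth can open into a bundle of weaker shocks. A reservoir of states close to the upper one, on which the flux is almost constant, keeps the bundle open for a unit of time. The weaker shocks account for almost all the dissipation, and the operation is repeated on each of them. In the limit the strength of the shocks tends to $0$, while a positive part of the dissipation survives. We never compute the solution exactly: we trap it between barriers which are stable under small changes of the flux, and we use this freedom to obtain \eqref{E_gnl} or \eqref{E_lpt}.

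In our examples $f''$ vanishes on a Cantor set of positive measure. We do not settle the problem for fluxes which are $C^\infty$ and also satisfy \eqref{E_lpt}, such as the flux of the multidimensional Burgers equation.

\subsection{Structure of the paper}
Section \ref{S_prel} collects the standard facts that we use. Theorems \ref{T_1d} and \ref{T_sing} are proved in Sections \ref{S_1d} and \ref{S_sing}. The last two sections do not depend on these. In Section \ref{S_block} we describe one folding step and prove its stability (Proposition \ref{P_step}). In Section \ref{S_counter} we iterate it: we construct first the flux, then the solution, and finally we compute the dissipation.

\section{Preliminaries}\label{S_prel}

\subsection{Entropy solutions and barriers}
Write $X=(t,x)$ and $A(v)=(v,f(v))$, and let $\dv$ be the divergence in $X$. For $k\in\R$ set
\[
\bq_k^+(v):=A(\max\{v,k\})-A(k),\qquad \bq_k^-(v):=A(k)-A(\min\{v,k\}).
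\]
A bounded function $V$ is a \emph{subsolution} in an open set if $\dv\bq^+_k(V)\le0$ there for all $k$, a \emph{supersolution} if $\dv\bq_k^-(V)\le0$ for all $k$, and an \emph{entropy solution} if it is both.

We use the following results of Kruzhkov's theory \cite{Kru,BK}. Problem \eqref{E_cl} has a unique bounded entropy solution in $C([0,+\infty);L^1_\loc)$. It takes values in every closed interval containing the values of $u_0$, it depends continuously in $L^1_\loc$ on uniformly bounded data, and it belongs to $\BV_\loc([0,+\infty)\times\R^d)$ if $u_0\in\BV$. If $V$ is a subsolution and $V'$ is a supersolution, the doubling of variables gives
\begin{equation}\label{E_kato}
\partial_t(V-V')^++\dv_x\big[\one_{\{V>V'\}}(f(V)-f(V'))\big]\le0.
\end{equation}

For an entropy solution $u$ set $\mu_k:=-\dv\bq_k^+(u)$. Since $\dv A(u)=0$, also $\mu_k=-\dv\bq_k^-(u)$. Writing $\eta$, up to an affine function, as a superposition of the functions $(v-k)^+$, we get
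\begin{equation}\label{E_superp}
\mu_\eta=\int\mu_k\,\eta''(dk).
\end{equation}

Let $V$ be piecewise constant, with a locally finite family of smooth faces of discontinuity. On a face let $v<v'$ be the two values, and let $\bn$ be a space-time normal pointing to the side where $V=v$. Computing the divergences, we see that $V$ is a subsolution, respectively a supersolution, if and only if on each face and for all $k\in[v,v']$
\begin{equation}\label{E_jump}
\bn\cdot(A(v')-A(k))\ge0,\qquad\text{respectively}\qquad \bn\cdot(A(k)-A(v))\le0.
\end{equation}
If $\bn=(0,\nu)$, both conditions hold when the maximum of $\nu\cdot f$ on $[v,v']$ is attained at both endpoints.

If $P$ is an invertible matrix and $x_0,\lambda\in\R^d$, then $w(t,p)=u(t,x_0+t\lambda+Pp)$ is an entropy solution with flux $P^{-1}(f(v)-\lambda v)$. The dissipation of $u$ is $|\det P|$ times the image of the dissipation of $w$ under this change of variables.

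\subsection{Densities}
Let $\varsigma$ be a Radon measure and $E$ a Borel set. We need two consequences of \cite[Theorem 2.56]{AFP}.
\begin{enumerate}
\item[(D1)] If $\varsigma(E)=0$, then $\varsigma(B_r(X))=o(r^d)$ for $\mathcal H^d$-a.e.\ $X\in E$.
\item[(D2)] If $E$ has $\sigma$-finite $\mathcal H^d$ measure and $\varsigma(B_r(X))=o(r^d)$ for all $X\in E$, then $\varsigma(E)=0$.
\end{enumerate}

\section{Concentration in one space dimension}\label{S_1d}

In this section $d=1$, and $L$ is the Lipschitz constant of $f$ on $[-\|u_0\|_\infty,\|u_0\|_\infty]$. We only need to consider $k$ in this interval, since otherwise $\mu_k=0$.

\begin{lemma}\label{L_cut}
For every $k$ and $h>0$ there are $L$-Lipschitz curves $\gamma_i:[0,+\infty)\to\R$, $i\in\Z$, with $\gamma_i(0)=ih$ and $\gamma_i\le\gamma_{i+1}$, such that the open sets
$\Omega_i:=\{t>0,\ \gamma_i(t)<x<\gamma_{i+1}(t)\}$ satisfy
\begin{equation}\label{E_cut}
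\mu_k(\Omega_i)\le\min\bigg\{\int_{ih}^{(i+1)h}(u_0-k)^+dx,\ \int_{ih}^{(i+1)h}(u_0-k)^-dx\bigg\}.
\end{equation}
\end{lemma}

\begin{proof}
{\it Step 1}. Assume that $u_0\in\BV$. The field $Z=(Z^0,Z^1):=\bq_k^+(u)+\bq_k^-(u)$ satisfies $|Z^1|\le LZ^0$ and $\dv Z\le0$. Let $\phi_\e$ be a mollifier supported in $\{t<0\}$. The field $Z_\e:=Z*\phi_\e+(\e,0)$ is smooth on $\{t\ge0\}$ and has the same two properties. Let $\gamma_i^\e$ solve
\[
\dot\gamma_i^\e=\frac{Z_\e^1}{Z_\e^0}(t,\gamma_i^\e),\qquad\gamma_i^\e(0)=ih.
\]
These curves are ordered and $L$-Lipschitz, so along a sequence $\e\to0$ they converge locally uniformly to ordered curves $\gamma_i$. Since $Z_\e$ is tangent to the graph of $\gamma_i^\e$, cutting it off along this graph creates no divergence. In the limit we obtain
\[
\dv\big(\one_{\{x<\gamma_i(t)\}}Z\big)\le0,\qquad\dv\big(\one_{\{x>\gamma_i(t)\}}Z\big)\le0 .
\]
Restrict these measures to the graph of $\gamma_i$. With $\bn=(-\dot\gamma_i,1)$, we find that for a.e.\ $t$ the left trace of $Z$ satisfies $Z\cdot\bn\ge0$ and the right trace satisfies $Z\cdot\bn\le0$.

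The function $u$ has strong traces, and for every $v$ at least one of the vectors $\bq_k^\pm(v)$ is zero. Hence the same inequalities hold separately for $\bq^+_k(u)$ and $\bq_k^-(u)$. Thus both fields have nonnegative outward flux through the lateral boundary of $\Omega_i$. Both have divergence $-\mu_k$ and a nonnegative time component. The Gauss--Green formula on $\Omega_i\cap\{t<T\}$ gives \eqref{E_cut} as $T\to+\infty$.

{\it Step 2}. In general, choose $u_0^n\in\BV$ with $\|u_0^n\|_\infty\le\|u_0\|_\infty$ and $u^n_0\to u_0$ in $L^1_\loc$. The corresponding measures $\mu_k^n$ converge weakly to $\mu_k$, and up to a subsequence the curves $\gamma_i^n$ converge locally uniformly to curves $\gamma_i$. Every open set compactly contained in $\Omega_i$ is contained in $\Omega_i^n$ for large $n$. So \eqref{E_cut} follows by lower semicontinuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T_1d}]
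Let $\Gamma_k$ be the union of the graphs given by Lemma \ref{L_cut} for $h=2^{-n}$, $n\in\N$. Let $u_0^h$ be equal to the average of $u_0$ on each interval $(ih,(i+1)h)$. Where $u_0^h\ge k$ we have $(u_0-k)^-\le|u_0-u_0^h|$, and where $u_0^h\le k$ we have $(u_0-k)^+\le|u_0-u_0^h|$. A bounded set $E$ meets only regions $\Omega_i$ whose base lies in some interval $[-R,R]$ independent of $h\le1$. Therefore
\[
\mu_k(E\setminus\Gamma_k)\le\int_{-R}^R|u_0-u_0^h|\,dx\to0\qquad\text{as }h=2^{-n}\to0,
\]
and $\mu_k$ is concentrated on $\Gamma_k$.

It remains to remove the dependence on $k$. Let $\Gamma:=\bigcup_{k'\in\Q}\Gamma_{k'}$. Testing with a cut-off function gives, for small $r$,
\[
\mu_k(B_r(X))\le Cr,\qquad\mu_k(B_r(X))\le\mu_{k'}(B_{2r}(X))+C|k-k'|r .
\]
The first inequality implies $\mu_k\ll\mathcal H^1$. The second one, together with (D1) applied to $\mu_{k'}$ for all $k'\in\Q$, gives $\mu_k(B_r(X))=o(r)$ for $\mathcal H^1$-a.e.\ $X\notin\Gamma$. By (D2), $\mu_k(\Gamma_k\setminus\Gamma)=0$. Hence every $\mu_k$ is concentrated on $\Gamma$, and by \eqref{E_superp} so is $\mu_\eta$.
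\end{proof}

\section{Singularity of the dissipation}\label{S_sing}

Let $\phi_r$ be a standard even mollifier on $\R^{d+1}$. For $X=(t,x)$ with $t>r$, let $\nu^r_X$ be the image under $u$ of the probability measure $\phi_r(X-Y)dY$, and set
\[
\chi^r(X,v):=\nu^r_X((v,+\infty))=\big(\one_{\{u>v\}}*\phi_r\big)(X),\qquad\mu^r(X,v):=(\mu_v*\phi_r)(X).
\]
The computation in the next lemma comes from Perthame's proof of uniqueness through the kinetic formulation \cite{Per}.

\begin{lemma}\label{L_kin}
As $r\to0$,
\begin{equation}\label{E_kin1}
\int\mu^r(X,v)\,d\nu_X^r(v)\to0\qquad\text{in }L^1_\loc(\R^+\times\R^d),
\end{equation}
and for every $k$
\begin{equation}\label{E_kin2}
\big(1-2\chi^r(\cdot,k)\big)\mu^r(\cdot,k)\to0\qquad\text{in the sense of distributions}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\bq_v^+(u)=\int_v^{+\infty}A'(s)\one_{\{u>s\}}ds$, the function $\mu^r$ is Lipschitz in $v$ and $\partial_v\mu^r=A'(v)\cdot\nabla_X\chi^r$. Moreover $\mu^r=0$ for $|v|>\|u\|_\infty$. Multiply by $1-2\chi^r$ and integrate by parts on $(k,+\infty)$:
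\[
\dv\int_k^{+\infty}A'\chi^r(1-\chi^r)\,dv=-\big(1-2\chi^r(\cdot,k)\big)\mu^r(\cdot,k)-2\int_{(k,+\infty)}\mu^r\,d\nu^r .
\]
The left hand side tends to $0$ in distributions, because $\chi^r(1-\chi^r)\to0$ a.e.\ and this function vanishes for $|v|>\|u\|_\infty$. The choice $k<-\|u\|_\infty$ gives \eqref{E_kin1}, since $\mu^r\ge0$. Then the same identity gives \eqref{E_kin2}.
\end{proof}

Let $\Sigma$ be the set of Lebesgue points of $u$, and let $\tilde u$ be the Lebesgue value.

\begin{lemma}\label{L_graph}
For every $k$ it holds $\mu_k(\{X\in\Sigma:\tilde u(X)\ne k\})=0$.
\end{lemma}

\begin{proof}
Let $E\subset\{X\in\Sigma:\tilde u(X)<k\}$ be compact and let $\varphi\ge0$ be a test function. By \eqref{E_kin2},
\[
\int\Big[\big(1-2\chi^r(\cdot,k)\big)\varphi\Big]*\phi_r\,d\mu_k\to0 .
\]
The integrand converges to $\varphi$ at every point of $E$, and its absolute value is at most $\varphi*\phi_r$ everywhere. Hence $\int_E\varphi\,d\mu_k\le\int_{E^c}\varphi\,d\mu_k$. Letting $\varphi\searrow\one_E$ we get $\mu_k(E)=0$. The case $\tilde u>k$ is the same with the opposite sign.
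\end{proof}

\begin{proof}[Proof of Theorem \ref{T_sing}]
If $\mu_\eta$ is not singular, there is a compact set $E\subset\Sigma$ such that $\mu_\eta(E)>0$ and $\mu_\eta\llcorner E\le C\mathcal L^{d+1}$. Set $\mu_E^r(\cdot,k):=(\mu_k\llcorner E)*\phi_r\le\mu^r(\cdot,k)$. By Lemma \ref{L_graph} and \eqref{E_superp},
\begin{align*}
\int\mu_E^r(X,k)^2\,\eta''(dk)&\le\int\int_E\mu^r(X,k)\phi_r(X-Y)\,d\mu_k(Y)\,\eta''(dk)\\
&=\int_E\mu^r(X,\tilde u(Y))\phi_r(X-Y)\,d\mu_\eta(Y)\le C\int\mu^r(X,v)\,d\nu^r_X(v).
\end{align*}
For small $r$ the functions $\mu^r_E$ vanish outside a fixed compact set. By \eqref{E_kin1} they tend to $0$ in $L^2(\mathcal L^{d+1}\otimes\eta'')$, and hence in $L^1$. This is a contradiction, because their integral equals $\mu_\eta(E)$.
\end{proof}

\section{The building block}\label{S_block}

In this section $t\in[0,1]$ and the space variable is $p=(y,z)\in\R^2$.

\subsection{The model flux}
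Fix an interval $I=[a,b]$, points
\[
a<a_1<b_1<\dots<a_n<b_n<c<b,
\]
which we also denote by $v_0<v_1<\dots<v_{2n+2}$, and numbers $\Lambda\ge1$, $\sigma\in(0,\frac12]$, $\rho\in(0,\frac14]$. Let $G,H,S$ be smooth functions on $I$ such that
\begin{equation}\label{E_prof}
\begin{gathered}
0\le G,H\le1,\qquad GH=0,\qquad H(a_i)=H(b_i)=1\quad(1\le i\le n),\\
G(a)=1,\qquad G=0\text{ on }[a_1,b_n],\qquad G=1\text{ on }[c,b],\\
S=0\text{ on }[a,b_n],\qquad S=-G\text{ on }[b_n,c],\qquad S(b)=1,\qquad|S|\le1 .
\end{gathered}
\end{equation}
In particular $G+H\le1$ and $S\le G$. Assume also that $\sigma|S'|\le1$. The \emph{model flux} is
\[
F=(F_1,F_2):=(\Lambda H,\ \Lambda G+\sigma S).
\]
Fix $L\ge1+\max|F'|$ and set
\begin{equation}\label{E_par}
\kappa:=\frac\sigma\Lambda,\qquad\beta:=\frac{\rho\kappa}{20n},\qquad\e:=\frac{\beta}{20L}.
\end{equation}

\subsection{The barriers}
As in \cite{Bre}, we describe functions which are monotone in one variable through the graphs bounding their level sets. For $|y|<1$ let $\tau(y):=\frac{\kappa}{20n}\min\{1-|y|,\rho\}$ and
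\[
z_l^\pm(t,y):=
\begin{cases}
-y-10(l-1)\tau(y)&l=1,3,\dots,2n-1,\\
-y-10(l-1)\tau(y)\pm5\tau(y)&l=2,4,\dots,2n,\\
-y-\kappa(1-|y|)&l=2n+1,\\
-y-\kappa(1-|y|)&l=2n+2,\ y<0,\\
-3\pm t&l=2n+2,\ y>0.
\end{cases}
\]
Extend these functions with period $2$ in $y$. They are nonincreasing in $l$, and except in the last case their slopes lie in $[-\frac32,-\frac12]$. Define
\[
U^\pm(t,y,z):=a+\sum_{l=1}^{2n+2}(v_l-v_{l-1})\one_{\{z<z_l^\pm(t,y)\}} .
\]
Then $U^-\le U^+$, $U^\pm=b$ for $z<-4$ and $U^\pm=a$ for $z>1$. The values $a_i,b_i$ are taken in the thin triangle between $z_1^\pm$ and $z^\pm_{2n+1}$, which is the open tooth. The value $c$ is taken in the reservoir, which lies below the right half of the tooth.

\begin{lemma}\label{L_model}
For the flux $F$, the function $U^-$ is a subsolution and $U^+$ is a supersolution.
\end{lemma}

\begin{proof}
We list the faces in one period. For the stationary ones, we check that $\nu\cdot F$ is maximal at both endpoints of the jump. On the graph of $z_l^\pm$ we take $\nu=(-\partial_yz_l^\pm,1)$.
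\begin{enumerate}[(1)]
\item For $l=1$ the jump is $[a,a_1]$, and there $\nu\cdot F=\Lambda(G+H)$.
\item For $2\le l\le2n$ the jump is $[v_{l-1},v_l]\subset[a_1,b_n]$, and there $\nu\cdot F=\nu_1\Lambda H$ with $\nu_1>0$.
\item For $l=2n+1$ and $y>0$ the jump is $[b_n,c]$ and $\nu=(1-\kappa,1)$, so $\nu\cdot F=(\Lambda-\sigma)(G+H)$.
\item For $l=2n+1$ and $y<0$ the jump is $[b_n,b]$ and $\nu=(1+\kappa,1)$, so
\[
\nu\cdot F=(\Lambda+\sigma)H+\Lambda G+\sigma S\le\Lambda+\sigma,
\]
with equality at $b_n$ and $b$.
\item On $\{y=0\}$ the jump is $[c,b]$ and $\nu=(1,0)$, so $\nu\cdot F=0$.
\item On $\{y=1\}$ the jump is $[a,b]$ for $|z|<1$, and $[c,b]$ for $-3\pm t<z<-1$. In both cases $\nu=(-1,0)$, and $\nu\cdot F=-\Lambda H\le0$ vanishes at $a$, $c$, $b$.
\end{enumerate}
The only moving face is $\{z=-3\pm t\}$, with jump $[c,b]$ and $\bn=(\mp1,0,1)$. There the required inequality in \eqref{E_jump} holds because $|F_2'|=\sigma|S'|\le1$ on $[c,b]$.
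\end{proof}

\begin{lemma}\label{L_pert}
Let $\tilde F\in C^1(I;\R^2)$ satisfy $|\tilde F'-F'|\le\e$, and set
\[
V^\pm(t,y,z):=U^\pm\big(t,\ y\mp2\e t\cos\pi y,\ z\mp15\e Lt\big).
\]
For the flux $\tilde F$, the function $V^-$ is a subsolution and $V^+$ is a supersolution.
\end{lemma}

\begin{proof}
Since $\e\le1/20$, the change of variables is a diffeomorphism. Consider a face of $U^+$ with jump $[v,v']$ and normal $(-s,\nu)$, normalized as in the previous proof. The corresponding face of $V^+$ has normal
\[
\bn=\big(-s-2\e\nu_1\cos\pi y-15\e L\nu_2,\ \ \nu_1(1+2\pi\e t\sin\pi y),\ \ \nu_2\big).
\]
For $k\in(v,v']$ let $\mathsf d,\tilde{\mathsf d}$ be the difference quotients of $F,\tilde F$ between $v$ and $k$. We know that $\nu\cdot\mathsf d\le s$, $|\tilde{\mathsf d}-\mathsf d|\le\e$ and $|\tilde{\mathsf d}|\le L$. We have to show that $\bn\cdot(1,\tilde{\mathsf d})\le0$.

If $\nu_2=1$, then $0\le\nu_1\le\frac32$ and
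\[
\bn\cdot(1,\tilde{\mathsf d})\le(\nu\cdot\mathsf d-s)+3\e-15\e L+2\e+3\pi\e L\le0 .
\]
Otherwise we are in case (5) or (6), and $s=\nu_2=0$. Either $\nu_1=1$ and $y$ is within $2\e$ of an even integer, or $\nu_1=-1$ and $y$ is within $2\e$ of an odd integer. Thus $\nu_1\cos\pi y\ge\frac34$. Since $\nu\cdot\tilde{\mathsf d}\le\e$,
\[
\bn\cdot(1,\tilde{\mathsf d})\le-\tfrac32\e+(1+2\pi\e)\e\le0 .
\]
For $V^-$ take the difference quotients between $k$ and $v'$, so that $\nu\cdot\mathsf d\ge s$. The terms of $\bn$ which contain $\e$ change sign, and the same estimates give $\bn\cdot(1,\tilde{\mathsf d})\ge0$.
\end{proof}

\subsection{From one transition to many}
For $N>0$ let $R_N:=(-N,N)\times(-8,8)$.

\begin{definition}
A function $w$ on $(0,1)\times R_N$ is an \emph{$I$-transition} if, almost everywhere, $w\in I$, $w=\max I$ for $z<-6$ and $w=\min I$ for $z>6$.
\end{definition}

Given $N'>0$, $h\in\Z$ and $1\le i\le n$, define
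\begin{equation}\label{E_M}
M:=\begin{pmatrix}(1-2\rho)/N'&\beta\\-(1-2\rho)/N'&0\end{pmatrix},\qquad
\Phi_{h,i}(p'):=\big(2h,-(20i-10)\beta\big)+Mp' .
\end{equation}
The second component of $\Phi_{h,i}^{-1}(y,z)$ is $\bar z:=(y-2h+z)/\beta+20i-10$. In the strip $|y-2h|\le1-\rho$ we have $\tau=\beta$, and therefore
\begin{equation}\label{E_inner}
U^\pm=b_i\quad\text{if }-10<\bar z<\pm5,\qquad U^\pm=a_i\quad\text{if }\pm5<\bar z<10 .
\end{equation}
Let $p'=(y',z')\in\overline{R_{N'}}$ and $(y,z)=\Phi_{h,i}(p')+(o_1,o_2)$, with $|o_1|+|o_2|<\beta$. Since $20n\beta\le\rho/2$,
\begin{equation}\label{E_geom}
|y-2h|\le1-\rho,\qquad|z|<1,\qquad|\bar z-z'|<1 .
\end{equation}
In particular, even after independent translations of this size, the $n$ parallelograms $\Phi_{h,i}(\overline{R_{N'}})$ are disjoint and contained in the square $(2h-1,2h+1)\times(-1,1)$. We call this square a \emph{tile}.

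\begin{proposition}\label{P_step}
Let $\tilde F$ be as in Lemma \ref{L_pert}. Let $w\in C([0,1];L^1(R_N))$ be an entropy solution with flux $\tilde F$ and an $I$-transition, and assume that
\[
U^-(0)\le w(0)\le U^+(0)\qquad\text{in }R_N .
\]
If $2|h|+1\le N-L$ and $e\in\R^2$ satisfies $|e|\le\e$, then $(t,p')\mapsto w(t,\Phi_{h,i}(p')+te)$ is an $[a_i,b_i]$-transition on $(0,1)\times R_{N'}$.
\end{proposition}

\begin{proof}
The functions $w$ and $V^+$ coincide for $|z|>6$. So we can integrate \eqref{E_kato} in $z$, and $\Theta(t,y):=\int_{-8}^8(w-V^+)^+dz$ satisfies
\[
\Theta_t+\Psi_y\le0,\qquad|\Psi|\le L\Theta,\qquad\Theta(0)=0
\]
for some function $\Psi$. Hence $\Theta=0$ for $|y|<N-Lt$. The same argument applies to $(V^--w)^+$. Thus $V^-\le w\le V^+$ for $|y|<N-L$, and in particular in the tile with index $h$.

The value of $V^\pm$ at $(t,\Phi_{h,i}(p')+te)$ is the value of $U^\pm$ at $(t,\Phi_{h,i}(p')+(o_1,o_2))$, where $|o_1|+|o_2|\le4\e+15\e L<\beta$. By \eqref{E_inner} and \eqref{E_geom}, both values belong to $[a_i,b_i]$, both are $b_i$ if $z'<-6$, and both are $a_i$ if $z'>6$.
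\end{proof}

\section{The counterexamples}\label{S_counter}

Theorems \ref{T_smooth} and \ref{T_lpt} come from the same construction. They differ only in the choice of the numbers $m_j$ and $N_j$ in Section \ref{Ss_flux}. We identify $\R^2$ with the span of $\be_1,\be_2$ in $\R^d$, and a hat denotes the projection onto it. The solution will depend only on $(t,x_1,x_2)$.

\subsection{The Cantor set of values}
For $j\ge0$ let
\[
n_j:=2^{(2d+2)^{j+1}},\qquad\rho_j:=\frac1{n_j},\qquad\ell_0:=1,\qquad\ell_{j+1}:=\frac{(1-\rho_j)\ell_j}{n_j},\qquad g_j:=\frac{\rho_j\ell_j}{n_j+1}.
\]
Let $\mathcal I_0:=\{[0,1]\}$. Inside each $I\in\mathcal I_j$ place $n_j$ closed intervals $[a_i,b_i]$ of length $\ell_{j+1}$, leaving $n_j+1$ gaps of length $g_j$. These are the \emph{children} of $I$, and they form the family $\mathcal I_{j+1}$. Note that $g_{j+1}<g_j\le\ell_{j+1}$, and that distinct intervals of $\mathcal I_{j+1}$ are at distance at least $g_j$.

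The following notion is needed only for Theorem \ref{T_lpt}. A sequence of positive numbers $x_j$ is \emph{tame} if $x_j\le n_j^C$ for some $C$ independent of $j$. Since $n_{j+1}=n_j^{2d+2}$, sums, products and shifts of tame sequences are tame. Moreover
\begin{equation}\label{E_tame}
x_{j+1}\le y_jx_j^{d+1}\ \text{ with $y_j$ tame}\qquad\Longrightarrow\qquad x_j\text{ is tame}.
\end{equation}
Indeed $x_j,y_j\le n_j^C$ gives $x_{j+1}\le n_j^{C(d+2)}\le n_{j+1}^C$. In particular $1/\ell_j$ and $1/g_j$ are tame.

For $I=[a,b]\in\mathcal I_j$ let $c:=b-g_j/8$. We choose smooth profiles satisfying \eqref{E_prof} as follows.
\begin{enumerate}[(1)]
\item $G_I=1$ within distance $g_j/4$ of $a$ and $b$, and $G_I=0$ on $[a+g_j/2,b-g_j/2]$.
\item $H_I=G_{I'}$ on each child $I'$, $H_I=1$ on the gaps between two children, and $H_I$ is supported in $(a+g_j/2,b-g_j/2)$.
\item $S_I$ is defined on $\R$ and supported in $[b_{n_j},b+g_j)$. So it vanishes on the other intervals of $\mathcal I_j$ and on all the intervals of $\mathcal I_{j+1}$.
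\end{enumerate}
Set $H_j:=\sum_{I\in\mathcal I_j}H_I$ and $S_j:=\sum_{I\in\mathcal I_j}S_I$.

For $j\ge1$ and $I\in\mathcal I_j$, let $v_I$ be the midpoint of $I$. Let $\varphi_I$ be a cut-off function which equals $1$ on $I$ and is supported in its open $g_{j-1}/2$-neighborhood. The function
\[
\zeta_j(v):=v+\sum_{I\in\mathcal I_j}(v_I-v)\varphi_I(v)
\]
is constant on each $I\in\mathcal I_j$ and satisfies $|\zeta_j(v)-v|\le\ell_j$. Hence
\[
\psi_j(v):=\int_0^v\big(\zeta_j,\zeta_j^2,\dots,\zeta_j^d\big)\,ds
\]
is affine on each $I\in\mathcal I_j$. We build all these functions by rescaling fixed cut-offs. Then for every fixed $m$ the $C^m$ norms of $G_I$ ($I\in\mathcal I_j$), $H_j$, $S_j$ and $\psi_j$ are tame. Let $D_j\ge1$ be a tame bound for $|G_I'|$, $|H_j'|$ and $|S_j'|$.

Starting from $\Lambda_0:=1$ and $\sigma_0:=1/(2D_0)$, define
\begin{equation}\label{E_rec}
\begin{gathered}
L_j:=4\Lambda_jD_j,\qquad\beta_j:=\frac{\rho_j\sigma_j}{20n_j\Lambda_j},\qquad\e_j:=\frac{\beta_j}{20L_j},\\
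\Lambda_{j+1}:=\frac{\Lambda_j}{\beta_j},\qquad\sigma_{j+1}:=\frac1{40L_jD_{j+1}} .
\end{gathered}
\end{equation}
This agrees with \eqref{E_par}. So to each $I\in\mathcal I_j$ corresponds a building block, with model flux $F_I=(\Lambda_jH_I,\Lambda_jG_I+\sigma_jS_I)$ and barriers $U_I^\pm$. The sequence $\Lambda_j$ increases to $+\infty$, and $\Lambda_{j+1}/\Lambda_j^3$ is tame. By \eqref{E_tame}, the sequences $\Lambda_j$, $L_j$, $1/\beta_j$ and $1/\e_j$ are tame.

\subsection{The flux}\label{Ss_flux}
For $\varphi\in C^1([0,1];\R^d)$ and $s=(s_0,\dots,s_d)\in[0,1]^{d+1}$, let $\Delta_\varphi(s)$ be the determinant of the matrix with rows $(1,\varphi'(s_i))$.

\begin{lemma}\label{L_generic}
For every such $\varphi$, every $j\ge1$ and every $\vartheta>0$, there is $\theta\in(0,\vartheta)$ such that
\[
\mathcal L^{d+1}\Big(\Big\{s:|\Delta_{\varphi+\theta\psi_j}(s)|<\vartheta^d\ell_j^{2d^2}\Big\}\Big)\le C_d\,\ell_j,
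\]
where $C_d$ depends only on $d$.
\end{lemma}

\begin{proof}
Outside a set of measure at most $3d(d+1)\ell_j$, the coordinates of $s$ are at mutual distance at least $3\ell_j$. For such $s$, the function $\theta\mapsto\Delta_{\varphi+\theta\psi_j}(s)$ is a polynomial of degree $d$. Its leading coefficient is the Vandermonde determinant of the numbers $\zeta_j(s_i)$, whose modulus is at least $\ell_j^{d(d+1)/2}$. If $\theta$ is at distance at least $\vartheta\ell_j$ from all the complex roots, the modulus of the polynomial is therefore at least $\vartheta^d\ell_j^{2d^2}$. This excludes at most a fraction $2d\ell_j$ of the interval $(0,\vartheta)$, and Fubini's theorem concludes the proof.
\end{proof}

We now choose by induction numbers $N_j$, $\delta_j$ and smooth fluxes $f_j$ on $[0,1]$. We always require that
\begin{equation}\label{E_N1}
(1-\rho_j)N_j\text{ is an odd integer},\qquad\rho_jN_j\ge L_j .
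\end{equation}
Let $M_j$ be the matrix \eqref{E_M} with parameters $\rho_j$, $\beta_j$ and $N'=N_{j+1}$. Set $P_0:=\mathrm{Id}$ and $P_{j+1}:=P_jM_j$. Since $\|M_j\|\le1$ and $\det M_j=(1-2\rho_j)\beta_j/N_{j+1}$,
\begin{equation}\label{E_P}
|P_{j+1}\be_1|\le\frac2{N_{j+1}},\qquad P_{j+1}\be_2=\beta_jP_j\be_1,\qquad\|P_{j+1}^{-1}\|\le\frac{2N_{j+1}}{\beta_j}\|P_j^{-1}\| .
\end{equation}
Write $T_j:=\Lambda_jH_j+\beta_j\sigma_{j+1}S_{j+1}$. Fix $N_0$ satisfying \eqref{E_N1}, and set
\[
f_0:=T_0\be_1+\big(G_{[0,1]}+\sigma_0S_0\big)\be_2,\qquad\delta_0:=\e_0/2 .
\]

Let $j\ge1$. Put $m_j:=j$ for Theorem \ref{T_smooth}, and $m_j:=m$ for Theorem \ref{T_lpt}. We choose $N_j$ satisfying \eqref{E_N1} and
\begin{equation}\label{E_N2}
N_j\ge8\|T_j\|_{C^{m_j}}/\delta_{j-1}.
\end{equation}
For Theorem \ref{T_lpt} we take the smallest such number. For Theorem \ref{T_smooth} we take it so large that also
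\begin{equation}\label{E_N3}
N_j>N_{j-1},\qquad\omega\ge\Lambda_{j+2}\quad\text{on }(0,1/N_j).
\end{equation}
This is possible because the whole sequence $(\Lambda_j)$ has already been fixed. Next let $\vartheta_j:=\delta_{j-1}/(4\|\psi_j\|_{C^{m_j}})$. Let $\theta_j\in(0,\vartheta_j)$ be given by Lemma \ref{L_generic} for $\varphi=f_{j-1}+T_jP_j\be_1$, and define
\begin{equation}\label{E_fj}
\begin{gathered}
f_j:=f_{j-1}+T_jP_j\be_1+\theta_j\psi_j,\\
\delta_j:=\min\bigg\{\frac{\delta_{j-1}}2,\ \frac{\e_j}{2\|P_j^{-1}\|},\ \vartheta_j^d\ell_j^{2d^2+1}\bigg\}.
\end{gathered}
\end{equation}
Each of the two terms added to $f_{j-1}$ has $C^{m_j}$ norm at most $\delta_{j-1}/4$. Hence $f_j$ converges to a flux $f$, of class $C^\infty$ in the first case and $C^m$ in the second, and
\begin{equation}\label{E_tail}
|f'-f_j'|\le\delta_j\qquad\text{on }[0,1].
\end{equation}

\begin{proposition}\label{P_gnl}
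The flux $f$ satisfies \eqref{E_gnl}. With the choices made for Theorem \ref{T_lpt}, it satisfies \eqref{E_lpt}.
\end{proposition}

\begin{proof}
Fix a unit vector $(\xi_0,\xi)$ and let $E_j:=\{v\in[0,1]:|\xi_0+\xi\cdot f'(v)|\le\delta_j\}$. If $s\in E_j^{d+1}$, by \eqref{E_tail} the matrix with rows $(1,f_j'(s_i))$ maps $(\xi_0,\xi)$ to a vector whose entries have modulus at most $2\delta_j$. The entries of this matrix are bounded uniformly in $j$, so $|\Delta_{f_j}(s)|\le C\delta_j$. By \eqref{E_fj}, this is less than $\vartheta_j^d\ell_j^{2d^2}$ as soon as $C\ell_j<1$. The choice of $\theta_j$ then gives
\begin{equation}\label{E_sublevel}
\mathcal L^1(E_j)^{d+1}\le C_d\,\ell_j
\end{equation}
for all large $j$, uniformly in $(\xi_0,\xi)$. This proves \eqref{E_gnl}.

In the case of Theorem \ref{T_lpt}, let $x_j:=1/\delta_j$, and let $y_j$ denote tame sequences. We have $\|P_{j-1}^{-1}\|\le x_{j-1}$ and $1/\vartheta_j\le y_jx_{j-1}$, and $N_j\le y_jx_{j-1}$ by minimality. So $\|P_j^{-1}\|\le y_jx_{j-1}^2$ by \eqref{E_P}, and $x_j\le y_jx_{j-1}^d$ by \eqref{E_fj}. By \eqref{E_tame}, $x_j$ is tame. Since $\ell_j\le1/n_{j-1}$, there is $\alpha>0$ such that $\ell_j\le\delta_{j+1}^{\alpha(d+1)}$ for all $j\ge1$. If $\delta_{j+1}<\delta\le\delta_j$ and $j$ is large, \eqref{E_sublevel} bounds the left hand side of \eqref{E_lpt} by $C\delta_{j+1}^\alpha\le C\delta^\alpha$. The remaining values of $\delta$ are covered by enlarging $C$.
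\end{proof}

For $I\in\mathcal I_j$ let $\lambda_I\in\R^2$ be the constant value of $\sum_{i=1}^j\theta_i\hat\psi_i'$ on $I$. Note that $|\lambda_I|\le1$.

\begin{lemma}\label{L_local}
Let $I\in\mathcal I_j$ and $\tilde F_I(v):=P_j^{-1}(\hat f(v)-\lambda_Iv)$. Then $|\tilde F_I'-F_I'|\le\e_j$ on $I$. Moreover $|P_j^{-1}(\lambda_{I'}-\lambda_I)|\le\e_j$ for every child $I'$ of $I$.
\end{lemma}

\begin{proof}
We claim that on $I$, up to an additive constant,
\begin{equation}\label{E_local}
\hat f_j(v)=\lambda_Iv+P_j\big(F_I(v)+\beta_j\sigma_{j+1}S_{j+1}(v)\be_1\big).
\end{equation}
For $j=0$ this is the definition of $f_0$. On a child $I'$ we have $F_I=\Lambda_jG_{I'}\be_1$ and $S_{j+1}=S_{I'}$. By \eqref{E_rec} and \eqref{E_P}, the last term in \eqref{E_local} is then equal to
\[
\big(\Lambda_jG_{I'}+\beta_j\sigma_{j+1}S_{I'}\big)P_j\be_1=\big(\Lambda_{j+1}G_{I'}+\sigma_{j+1}S_{I'}\big)P_{j+1}\be_2 .
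\]
Adding $T_{j+1}P_{j+1}\be_1+\theta_{j+1}\hat\psi_{j+1}$ we obtain \eqref{E_local} for $I'$, and the claim follows by induction.

By \eqref{E_local} and \eqref{E_tail},
\[
|\tilde F_I'-F_I'|\le\beta_j\sigma_{j+1}D_{j+1}+\|P_j^{-1}\|\delta_j\le\frac{\e_j}2+\frac{\e_j}2 .
\]
The last statement follows from $|\lambda_{I'}-\lambda_I|\le\delta_j$.
\end{proof}

\subsection{The solution}
We define finite families $\mathcal Q_j$ of \emph{cells}. A cell $Q\in\mathcal Q_j$ consists of an interval $I\in\mathcal I_j$ and a point $x_Q\in\R^2$. It has coordinates $p$, given by
\[
x=x_Q+t\lambda_I+P_jp,
\]
and it occupies the region where $t\in[0,1]$ and $p\in R_{N_j}$. The only cell in $\mathcal Q_0$ has $I=[0,1]$ and $x_Q=0$. A cell $Q\in\mathcal Q_j$ has one child $Q'\in\mathcal Q_{j+1}$ for each pair of integers $(h,i)$ with
\[
2|h|+1\le(1-\rho_j)N_j,\qquad1\le i\le n_j .
\]
The interval of $Q'$ is $I'=[a_i,b_i]$, and $x_{Q'}:=x_Q+P_j\Phi_{h,i}(0)$. Thus the coordinates of $Q$ and $Q'$ are related by
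\begin{equation}\label{E_change}
p=\Phi_{h,i}(p')+te,\qquad e=P_j^{-1}(\lambda_{I'}-\lambda_I),\qquad|e|\le\e_j .
\end{equation}
By \eqref{E_geom} and \eqref{E_N1}, the closures of the children are disjoint. They are distributed in $(1-\rho_j)N_j$ tiles of $Q$, with $n_j$ children in each, and they lie in the region
\begin{equation}\label{E_core}
|y|<N_j-L_j,\qquad|z|<1 .
\end{equation}

Let $u_0^0:=U_{[0,1]}^+(0)$ on $\R^2$. For $j\ge1$, obtain $u_0^j$ from $u_0^{j-1}$ by replacing it with $U_I^+(0,p)$ on the initial section of each cell of $\mathcal Q_j$. Here $I$ and $p$ are the interval and the coordinates of that cell. By \eqref{E_inner}, both the old and the new values belong to $I$. So $|u_0^j-u_0^{j-1}|\le\ell_j$, and $u_0^j$ converges uniformly to a function $u_0$ with values in $[0,1]$. Let $u$ be the entropy solution in $\R^+\times\R^2$ with flux $\hat f$ and initial datum $u_0$.

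\begin{proposition}\label{P_cells}
Let $Q\in\mathcal Q_j$ be a cell with interval $I$. In the coordinates of $Q$, the function $u$ is an $I$-transition on $(0,1)\times R_{N_j}$.
\end{proposition}

\begin{proof}
In these coordinates $u$ is an entropy solution with flux $\tilde F_I$. We first check that
\begin{equation}\label{E_data}
U_I^-(0)\le u_0\le U_I^+(0)\qquad\text{in }R_{N_j}.
\end{equation}
Outside the children of $Q$ we have $u_0=U_I^+(0)$. In a child with interval $I'=[a_i,b_i]$ we have $u_0\in I'$, and $u_0=U_{I'}^+(0)$ for $|z'|\ge1$ by \eqref{E_core}. In particular $u_0=b_i$ for $z'<-5$ and $u_0=a_i$ for $z'>5$. So \eqref{E_data} follows from \eqref{E_inner}.

For $j=0$, \eqref{E_data} holds on the whole plane. Lemmas \ref{L_pert} and \ref{L_local} and inequality \eqref{E_kato} give $V^-\le u\le V^+$ on $(0,1)\times\R^2$, so $u$ is a $[0,1]$-transition. If the statement holds for a cell, then it holds for its children by Proposition \ref{P_step}. The assumptions of that proposition follow from Lemma \ref{L_local}, \eqref{E_data}, \eqref{E_N1} and \eqref{E_change}.
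\end{proof}

\subsection{The dissipation}
Assign to each cell of $\mathcal Q_j$ the \emph{weight}
\[
W_j:=\ell_j\Lambda_jN_j\det P_j .
\]
By \eqref{E_rec} and the value of $\det M_j$, the children contained in one of its tiles have total weight
\begin{equation}\label{E_tile}
n_jW_{j+1}=(1-\rho_j)(1-2\rho_j)\ell_j\Lambda_j\det P_j .
\end{equation}
So all its children together have weight $(1-\rho_j)^2(1-2\rho_j)W_j$. Since $\sum_j\rho_j<+\infty$, the total weight of $\mathcal Q_j$ decreases to a number $W>0$.

For $Q\in\mathcal Q_j$ define, in the coordinates of $Q$, the function $\Xi_Q:=\varphi_1(y)\varphi_2(z)$. Here $\varphi_1\in C_c^\infty(-N_j,N_j)$ equals $1$ for $|y|\le N_j-1$, and $\varphi_2\in C_c^\infty(-8,8)$ equals $1$ for $|z|\le6$. Both take values in $[0,1]$ and have derivative bounded by $2$. By \eqref{E_core}, $\Xi_Q=1$ on the closures of the children of $Q$.

\begin{lemma}\label{L_mass}
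For every $\phi\in C_c^\infty(0,1)$ and $Q\in\mathcal Q_j$,
\[
\int\phi(t)\,\Xi_Q\,d\mu=W_j\bigg(2\int_0^1\phi\,dt+o(1)\bigg),
\]
where $o(1)\to0$ as $j\to\infty$, uniformly in $Q$.
\end{lemma}

\begin{proof}
Let $I=[a,b]$ be the interval of $Q$, and let $w$ be the solution in the coordinates of $Q$. After adding a constant, its flux $\tilde F$ satisfies $|\tilde F-F_I|\le1$ on $I$, by Lemma \ref{L_local}. The entropy $\eta(v):=\frac12(v-a)(v-b)$ has the same dissipation as $v^2/2$. Its flux is
\[
q(v)=\eta'(v)\tilde F(v)-\eta'(a)\tilde F(a)-\int_a^v\tilde F\,ds .
\]
On $I$ we have $|\eta|\le\ell_j$ and $|q|\le C\ell_j\Lambda_j$. Moreover $q(a)=0$ and
\[
q_2(b)=\Lambda_j\int_I(1-G_I)\,dv+O(\ell_j)=\ell_j\Lambda_j(1+o(1)),
\]
because $G_I=0$ on the children of $I$, whose total length is $(1-\rho_j)\ell_j$. Now
\[
\frac1{\det P_j}\int\phi\,\Xi_Q\,d\mu=\int\Big(\eta(w)\phi'\varphi_1\varphi_2+q_1(w)\phi\varphi_1'\varphi_2+q_2(w)\phi\varphi_1\varphi_2'\Big)\,dt\,dy\,dz .
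\]
The first two terms are $O(\ell_jN_j)$ and $O(\ell_j\Lambda_j)$. By Proposition \ref{P_cells}, the third one equals $q_2(b)\int\phi\int\varphi_1$, and $\int\varphi_1=2N_j+O(1)$. The statement follows, since $\Lambda_j$ and $N_j$ tend to $+\infty$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T_smooth} and \ref{T_lpt}]
The properties of $f$ were established in Section \ref{Ss_flux}. We first work in $\R^+\times\R^2$. Let $K_j$ be the union of the closures of the cells of $\mathcal Q_j$, and let
\[
K_\infty:=\bigcap_jK_j,\qquad K:=K_\infty\cap\{1/4\le t\le3/4\}.
\]

{\it Step 1: property (1)}. For $t\in(0,1)$ we have $\one_{K_{j+1}}\le\sum_{Q\in\mathcal Q_j}\Xi_Q\le\one_{K_j}$. By Lemma \ref{L_mass} and dominated convergence,
\[
\int_{K_\infty}\phi(t)\,d\mu=2W\int_0^1\phi\,dt\qquad\text{for all }\phi\in C_c^\infty(0,1).
\]
Hence $\mu(K)=W>0$.

{\it Step 2: property (3)}. Here we use \eqref{E_N3}. Let $X=(t_0,x_0)\in K$ and $r<1/N_1$. Choose $j\ge1$ such that $1/N_{j+1}\le r<1/N_j$, and set $i:=j+2$. Consider the tiles of the cells of $\mathcal Q_i$ which contain children. At each time they are disjoint translates of $P_i((-1,1)^2)$. They have area $4\det P_i$, they move with speed at most $1$, and by \eqref{E_P} their diameter is at most $4/N_i+4/N_{i-1}\le8r$. Those which meet $B_r(X)$ lie, at time $t_0$, in the disc of radius $10r$ about $x_0$. So there are at most $Cr^2/\det P_i$ of them.

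By \eqref{E_tile}, the cells of $\mathcal Q_{i+1}$ contained in these tiles have total weight at most $C\Lambda_ir^2$. The same bound holds for their descendants in any later generation, and the sum of the functions $\Xi_Q$ over these descendants equals $1$ on $K\cap B_r(X)$. Take $\phi\ge0$ with $\phi=1$ on $(t_0-r,t_0+r)$ and $\int\phi\le3r$. Applying Lemma \ref{L_mass} and letting the generation tend to infinity, we get
\[
\mu(K\cap B_r(X))\le C\Lambda_{j+2}r^3\le C\omega(r)r^3 .
\]

{\it Step 3: higher dimension and property (2)}. If $d>2$, regard $u$ as a function on $\R^+\times\R^d$ which does not depend on $x_3,\dots,x_d$. It is an entropy solution with flux $f$, and its dissipation is the product of the two-dimensional one with $\mathcal L^{d-2}$. We replace $K$ by $K\times[0,1]^{d-2}$, which preserves (1) and (3).

For every $j$, each $X\in K$ lies in the interior of a cell of $\mathcal Q_j$ (times $\R^{d-2}$). By Proposition \ref{P_cells}, in that cell $u$ takes values in an interval of length $\ell_j$. Hence $u$ is continuous at $X$. Testing with a cut-off function gives
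\[
\mu(B_r(X))\le Cr^d\operatorname*{ess\,osc}_{B_{2r}(X)}u=o(r^d).
\]
Thus $K\cap J=\emptyset$, and by (D2) the measure $\mu\llcorner K$ vanishes on sets of $\sigma$-finite $\mathcal H^d$ measure.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP} L.~Ambrosio, N.~Fusco and D.~Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{AMT} F.~Ancona, E.~Marconi and L.~Talamini, \emph{On the structure of entropy dissipation and regularity for quasi-entropy solutions to 1d scalar conservation laws and to isentropic Euler system with $\gamma=3$}, arXiv:2601.03739 (2026).

\bibitem{BK} Ph.~B\'enilan and S.~N.~Kruzhkov, \emph{Conservation laws with continuous flux functions}, NoDEA Nonlinear Differential Equations Appl., 3 (1996), pp.~395--419.

\bibitem{BBM} S.~Bianchini, P.~Bonicatto and E.~Marconi, \emph{A Lagrangian approach to multidimensional conservation laws}, SISSA preprint (2017).

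\bibitem{BM} S.~Bianchini and E.~Marconi, \emph{On the structure of $L^\infty$-entropy solutions to scalar conservation laws in one-space dimension}, Arch. Ration. Mech. Anal., 226 (2017), pp.~441--493; arXiv:1608.02811.

\bibitem{Bre} Y.~Brenier, \emph{$L^2$ formulation of multidimensional scalar conservation laws}, Arch. Ration. Mech. Anal., 193 (2009), pp.~1--19.

\bibitem{COW} G.~Crippa, F.~Otto and M.~Westdickenberg, \emph{Regularizing effect of nonlinearity in multidimensional scalar conservation laws}, in Transport equations and multi-D hyperbolic conservation laws, Lect. Notes Unione Mat. Ital. 5, Springer, 2008.

\bibitem{DOW} C.~De~Lellis, F.~Otto and M.~Westdickenberg, \emph{Structure of entropy solutions for multi-dimensional scalar conservation laws}, Arch. Ration. Mech. Anal., 170 (2003), pp.~137--184.

\bibitem{DLR} C.~De~Lellis and T.~Rivi\`ere, \emph{The rectifiability of entropy measures in one space dimension}, J. Math. Pures Appl., 82 (2003), pp.~1343--1367.

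\bibitem{Kru} S.~N.~Kruzhkov, \emph{First order quasilinear equations in several independent variables}, Mat. Sb. (N.S.), 81 (1970), pp.~228--255.

\bibitem{LPT} P.-L.~Lions, B.~Perthame and E.~Tadmor, \emph{A kinetic formulation of multidimensional scalar conservation laws and related equations}, J. Amer. Math. Soc., 7 (1994), pp.~169--191.

\bibitem{Mar} E.~Marconi, \emph{The rectifiability of the entropy defect measure for Burgers equation}, arXiv:2004.09932 (2020).

\bibitem{Per} B.~Perthame, \emph{Uniqueness and error estimates in first order quasilinear conservation laws via the kinetic entropy defect measure}, J. Math. Pures Appl., 77 (1998), pp.~1055--1064.

\bibitem{Sil} L.~Silvestre, \emph{Oscillation properties of scalar conservation laws}, Comm. Pure Appl. Math., 72 (2019), pp.~1321--1348; arXiv:1708.03401.

\end{thebibliography}

\end{document}
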